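\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\oh}{\mathrm o}
\newcommand{\Oh}{\mathrm O}

\begin{document}

\title[The orthogonality catastrophe for interacting fermions]
{The exact exponent in Anderson's orthogonality catastrophe for interacting fermions in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

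\begin{abstract}
We determine the exponent in Anderson's orthogonality catastrophe for a class of interacting, in general non-integrable, Fermi gases. The particles move in an interval of length $L$ at density $\rho$. They repel each other through a convex pair potential of arbitrary strength with non-increasing second derivative, such as $\lambda e^{-r}$ or $\lambda r^{-3}$. For all but countably many $\rho$, the ground states without and with an impenetrable impurity of radius $u$ at the boundary satisfy $|\langle\Psi_0,\Psi_u\rangle|^2=L^{-(\rho u)^2/K+\oh(1)}$. Here $K$ is the Luttinger parameter, defined through the compressibility. This is the exponent predicted by bosonisation. We also prove the corresponding X-ray edge law, and two-sided power laws at every density.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ spinless fermions move in $(0,L)$ and repel each other through a pair potential $W$. An impenetrable impurity of radius $u$ at the origin confines them to $(u,L)$. We study the overlap
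\begin{equation}
 \cS^N_L:=\langle\Psi_0,\Psi_u\rangle
\end{equation}
of the ground states without and with the impurity as $N,L\to\infty$ and $N/L\to\rho>0$.

For the ideal gas, Anderson \cite{And} predicted that a local scatterer with phase shift $\delta$ at the Fermi energy leads to $|\cS^N_L|^2\sim L^{-\delta^2/\pi^2}$. Power-law upper bounds were proved in \cite{KOS,GKM,GKMO}. Gebert \cite{Geb} obtained the exact exponent for a Dirac-$\delta$ perturbation, which amounts to a change of boundary condition on the half-axis. Related asymptotics of traces and determinants are found in \cite{FP,GK}. All these works concern $W=0$, where the overlap is a determinant of one-particle quantities.

In one dimension the interaction is expected to change the exponent. According to Haldane \cite{Hal}, the gas is described at low energy by a free boson field, whose stiffness $K$ is fixed by the equation of state. Bosonisation and boundary conformal field theory \cite{OFN,AL,Aff} then predict
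\begin{equation}\label{pred}
 |\cS^N_L|^2\sim L^{-q^2/K},
\end{equation}
where $q$ is the number of particles displaced by the boundary impurity. In our case $q=\rho u$. Luttinger-liquid relations for non-solvable models have been proved at weak coupling by renormalisation, see e.g.\ \cite{BM}, and overlaps have been computed in integrable models, see e.g.\ \cite{Ors}. We know of no proof of \eqref{pred} for a non-integrable gas with interaction throughout the volume.

Theorem \ref{main} below proves \eqref{pred} on the logarithmic scale, for an impenetrable impurity and a class of convex repulsive interactions. No smallness is required of $W$, $u$ or $\rho$. Theorem \ref{xray} shows that the same exponent governs the X-ray edge singularity, which Nozi\`eres and De~Dominicis \cite{ND} computed for the ideal gas.

In place of a determinant we use a convex minimisation problem for adapted displacements of the ground-state diffusion. This representation comes from the variational formula of F\"ollmer and Bou\'e--Dupuis \cite{BD,Leh}. The minimum is then found by a homogenisation argument. A slightly compressed gas supplies the trial displacement, and a slightly dilated gas supplies a dual trial field. Both come with exact inequalities, because every gap between neighbouring particles grows when the box is enlarged. In particular, we need no ellipticity bounds on $W''$ and no infinite-volume state.

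Several ingredients have precedents. Homogenisation and coupling for convex gradient fields go back to \cite{NS,FS}. The link between differences of solutions, linearisation and second derivatives of the effective energy is developed in \cite{AFK,AW}. Harmonic coordinates are due to Kozlov \cite{Koz}, and our estimate of the stress follows the resolvent method of \cite{KV}. Gap comparisons for other systems of Brownian particles appear in \cite{Tsa,Sar,AH}.

\section{Model and results}

We assume throughout that
\begin{equation}\label{W}\tag{W}
\begin{gathered}
 0\le W\in C^2((0,\infty)),\qquad W''\ge0\ \text{is non-increasing},\qquad \int_1^\infty rW(r)\dd r<\infty,\\
 \text{and either $W''$ is bounded, or $W''(r)\asymp r^{-\alpha-2}$ as $r\downarrow0$ for some $\alpha\ge2$.}
\end{gathered}
\end{equation}
In the bounded case we put $\alpha:=2$. Examples are $W=0$, $\lambda e^{-r}$, $\lambda/\sinh^2r$, $\lambda(1-r)_+^3$ and $\lambda r^{-\alpha}$ with $\alpha>2$, for any $\lambda>0$.

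An antisymmetric function is determined by its restriction to ordered configurations. For $0\le u<L$ we therefore define
\begin{equation}
 H_u:=-\frac12\sum_{i=1}^N\partial_i^2+\sum_{1\le i<j\le N}W(x_j-x_i)
 \quad\text{on}\quad \Omega_u:=\{u<x_1<\dots<x_N<L\}
\end{equation}
as the Friedrichs extension from $C_c^\infty(\Omega_u)$. Its lowest eigenvalue $E_N(L-u)$ is simple. The positive normalised ground state, extended by zero, is denoted by $\Psi_u$.

\begin{theorem}\label{main}
Assume \eqref{W}. Let $u,\rho>0$, and let $N=N_L$ satisfy $N/L\to\rho$. Then, as $L\to\infty$,
\begin{equation}
 L^{-\zeta_-+\oh(1)}\le|\cS^N_L|^2\le L^{-\zeta_++\oh(1)},\qquad \zeta_\pm=\zeta_\pm(u):=\frac{(\rho u)^2}{K_\pm(\rho)},
\end{equation}
with $K_\pm(\rho)\in(0,\infty)$ from Definition \ref{defK}. Outside an at most countable set of densities, which depends only on $W$, we have $K_+=K_-=:K$, and hence
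\begin{equation}
 \lim_{L\to\infty}\frac{\ln|\cS^N_L|^2}{\ln L}=-\frac{(\rho u)^2}{K(\rho)}.
\end{equation}
\end{theorem}

\begin{definition}[Luttinger parameter]\label{defK}
Let $e(a):=\lim_{L/N\to a}E_N(L)/N$, and let $p:=-e'$ be the pressure. In terms of the one-sided derivatives of $p$ at $a=1/\rho$,
\begin{equation}
 K_\pm(\rho):=\frac{\pi\rho^2}{\sqrt{-p'(a\pm)}}.
\end{equation}
\end{definition}

This is Haldane's relation $K=\pi\rho/c$, where $c=(\mathrm dp/\mathrm d\rho)^{1/2}$ is the speed of sound. The next lemma justifies the definition and the countability statement. It may be viewed as an analogue of the GHS inequality for ferromagnets.

\begin{lemma}\label{thermo}
The limit $e$ exists. The functions $E_N$ and $e$ are convex and $C^1$, and the pressures $P_N:=-E_N'$ and $p$ are convex. Moreover $P_N(N\,\cdot)\to p$ locally uniformly, and $p'(a\pm)<0$ for all $a>0$.
\end{lemma}

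Theorem \ref{main} is the case $T=\infty$ of a result on the core-hole Green function in imaginary time,
\begin{equation}
 \cG(T):=\big\langle\Psi_0,e^{-T(H_u-E_N(L-u))}\Psi_0\big\rangle ,
\end{equation}
where $\Psi_0$ is restricted to $\Omega_u$. This function decreases to $\cG(\infty)=|\cS^N_L|^2$.

\begin{theorem}[X-ray edge]\label{xray}
In the setting of Theorem \ref{main}, let $T_L\in(0,\infty]$ tend to infinity and put $M_L:=\min\{T_L,L\}$. Then
\begin{equation}\label{GT}
 M_L^{-\zeta_-+\oh(1)}\le\cG(T_L)\le M_L^{-\zeta_++\oh(1)}.
\end{equation}
If $\zeta_+=\zeta_-=:\zeta$ and $0<\omega_L\to0$, then
\begin{equation}\label{spec}
 \big\|1_{[0,\omega_L]}\big(H_u-E_N(L-u)\big)\Psi_0\big\|^2=\max\{\omega_L,1/L\}^{\zeta+\oh(1)}.
\end{equation}
\end{theorem}

Other repulsive impurities can be compared with impenetrable ones.

\begin{corollary}\label{soft}
Let $0\le u_1<u_2$. Let $V$ be bounded and non-increasing on $(u_1,\infty)$ and zero on $[u_2,\infty)$. If $N/L\to\rho$, the ground state $\Psi_V$ of $H_{u_1}+\sum_iV(x_i)$ satisfies
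\[
 L^{-\zeta_-(u_2)+\oh(1)}\le|\langle\Psi_0,\Psi_V\rangle|^2\le L^{-\zeta_+(u_1)+\oh(1)}.
\]
\end{corollary}

\begin{remarks}
(i) For $W=0$ we have $p(a)=\pi^2/(3a^3)$ and $K=1$. The phase shift of the impurity is $\delta=-\pi\rho u$, so we recover Anderson's exponent $\delta^2/\pi^2$ for phase shifts of any size.

(ii) As in \cite{Geb}, the particle number is subject only to $N/L\to\rho$.

(iii) Affleck \cite{Aff} relates the exponent to a finite-size energy. This relation is questioned in \cite{Geb}, because the $1/L$-term of the energy depends on how the thermodynamic limit is taken. In our model it holds once the finite-volume pressure is subtracted. Indeed, derivatives of convex functions converge at points where the limit is differentiable. So if $K_+=K_-$, Lemma \ref{thermo} gives
\[
 E_N(L-u)-E_N(L)-uP_N(L)=\frac{\pi c}{2L}\,\zeta+\oh(1/L).
\]

(iv) We do not prove that the exceptional set of densities is empty. For penetrable impurities we obtain only the bounds of Corollary \ref{soft}, and not the exact exponent.
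\end{remarks}

Section \ref{rep} contains the variational representation and the comparison of boxes. The theorems are proved in Section \ref{proof}. Lemma \ref{thermo} and the a priori estimates are proved in the appendix.

\section{Representation of the ground-state overlap}\label{rep}

We add a weak barrier between neighbours, which is removed at the end of Section \ref{proof}. Put $x_0:=0$, $x_{N+1}:=L$, $r_{ij}:=x_j-x_i$ and $g_k:=r_{k,k+1}$. For $\nu>0$ let
\begin{equation}
 \cW:=\sum_{0\le i<j\le N+1}W_{ij}(r_{ij}),\qquad
 W_{ij}(r):=W(r)1_{\{i\ge1,\,j\le N\}}+\nu r^{-\alpha-2}1_{\{j=i+1\}}.
\end{equation}
We write $\cW_\beta$ for the same expression with $x_0=\beta$, set equal to $+\infty$ outside $\Omega_\beta$. It increases with $\beta$. Until the barrier is removed, $\cG$ refers to the operators $-\frac12\Delta+\cW$ and $-\frac12\Delta+\cW_u$.

Let $\Psi=e^{-U}$ and $E=E(L)$ be the ground state and the energy of $H:=-\frac12\Delta+\cW$. Set
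\[
 \mu:=\Psi^2\dd x,\qquad b:=-\nabla U,\qquad \cL:=\Psi^{-1}(H-E)\Psi=-\tfrac12\Delta-b\cdot\nabla .
\]
The operator $\cL$ is self-adjoint and non-negative in $L^2(\mu)$. The following standard facts are proved in the appendix.

\begin{lemma}\label{basic}
The function $U$ is $C^3$ and convex, and $\partial_i\partial_jU\le0$ for $i\ne j$. The functions $U$, $\cW$ and their derivatives up to order two have all moments under $\mu$. For any finite set of lengths $L$, the equations $\mathrm dX=b(X)\dd\tau+\mathrm dB$, driven by one and the same Brownian motion $B$, have a jointly stationary solution with marginals $\mu$.
\end{lemma}

Functions of $x$ are evaluated at $X$ unless stated otherwise, and $\|\cdot\|$ is the $L^2$-norm of a random variable. The stress across the $k$th gap is
\[
 \sigma_k:=\sum_{i\le k<j}W_{ij}'(r_{ij})\le0,\qquad 0\le k\le N .
\]
Then $\partial_i\cW=\sigma_{i-1}-\sigma_i$. Differentiating $\frac12\Delta U-\frac12|\nabla U|^2+\cW=E$ gives
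\begin{equation}\label{force}
 \cL b_i=\sigma_i-\sigma_{i-1}.
\end{equation}
Hence $P=P(L):=-\E\sigma_k$ does not depend on $k$.

We call a process $F$ \emph{regular} if it is adapted and absolutely continuous in time, and if $F$ and $\dot F$ are square integrable on bounded time intervals. For $\varphi\in\operatorname{dom}\cL$, the process $\varphi(X)+\int\cL\varphi$ is a square-integrable martingale. Therefore
\begin{equation}\label{ito}
 \E[F\varphi]\Big|_{\tau_0}^{\tau_1}=\E\int_{\tau_0}^{\tau_1}\big(\dot F\varphi-F\cL\varphi\big)\dd\tau
\end{equation}
for regular $F$. In particular, $\E[F\cL\varphi]=\E[\dot F\varphi]$ if $F$ is a function of the stationary diffusions. The same holds after integration in time if $F$ has compact support in time.

Let $w=(w_0,\dots,w_{N+1})$ be a displacement such that $X_i+w_i$ is strictly increasing in $i$. Its cost per unit time is
\begin{equation}
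\begin{split}
 \cB(w)&:=\frac12\sum_{i=1}^N\dot w_i^2+\sum_{i<j}D_{ij}(w_j-w_i),\\
 D_{ij}(v)&:=W_{ij}(r_{ij}+v)-W_{ij}(r_{ij})-W_{ij}'(r_{ij})v\ge0 .
\end{split}
\end{equation}

Now let the left wall follow a piecewise continuous path $\beta:\R\to[0,u]$ with support in $(\tau_0,\tau_1)$. With $\mathbf P_x$ the Wiener measure on $[\tau_0,\tau_1]$ started at $x$, define
\[
 z(x):=\frac1{\Psi(x)}\int\exp\Big(-\int_{\tau_0}^{\tau_1}\big(\cW_{\beta(\tau)}(\omega_\tau)-E\big)\dd\tau\Big)\Psi(\omega_{\tau_1})\dd\mathbf P_x(\omega),
 \qquad \cZ(\beta):=\int z\dd\mu .
\]
Paths which leave $\Omega_{\beta(\tau)}$ at some time have weight zero. Both $z$ and $\cZ$ decrease with $\beta$, and $0\le z\le1$. By the Feynman--Kac formula, $\cZ$ does not depend on $\tau_0$ and $\tau_1$, and
\begin{equation}\label{FK}
 \cZ(u1_{[0,T]})=\cG(T)\,e^{-T(E(L-u)-E(L))}.
\end{equation}
We call $w$ \emph{admissible for $\beta$} if $w_0=\beta$, $w_{N+1}=0$, the processes $w_1,\dots,w_N$ are regular and vanish at $\tau_0$, and $X+w$ is strictly increasing in the index at all times.

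\begin{theorem}\label{var}
\textup{(i)} If $w$ is admissible for $\beta$ and vanishes at $\tau_1$, then
\[
 -\ln\cZ(\beta)\le P\int\beta\dd\tau+\E\int\cB(w)\dd\tau .
\]
\textup{(ii)} Suppose that the bound in \textup{(i)} is finite for some wall path $\beta'\ge\beta$ and some displacement. If $-\tau_0$ and $\tau_1$ are large, there is an admissible $w$ for $\beta$ with $0\le w_i\le u$ and
\[
 P\int\beta\dd\tau+\E\int\cB(w)\dd\tau\le-\ln\cZ(\beta)+1 .
\]
It can be realised on one filtered probability space together with the stationary diffusions for any given finite set of lengths.
\end{theorem}

\begin{proof}
We use two facts from \cite[Prop.~1, Thm.~2]{Leh}. First, if $Y=x+B+\int c\dd\tau$ with $c$ adapted, then the relative entropy of the law of $Y$ with respect to $\mathbf P_x$ is at most $\frac12\E\int|c|^2$. Second, every law which is absolutely continuous with respect to $\mathbf P_x$ arises in this way with equality, where $B$ is a Brownian motion in the filtration of $Y$.

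Apply the first fact to $Y=X+w$, conditionally on the state at time $\tau_0$. The Gibbs variational principle gives
\begin{equation}\label{gibbs}
 \E[-\ln z(X_{\tau_0})]\le\E\Big[\int\Big(\tfrac12|b+\dot w|^2+\cW_\beta(Y)-E\Big)\dd\tau+U(Y_{\tau_1})-U(X_{\tau_0})\Big].
\end{equation}
We have $E=\E[\frac12|b|^2+\cW]$ and $\cW_\beta(Y)-\cW(X)=\sum D_{ij}+\nabla\cW\cdot w-\sigma_0\beta$. By \eqref{force} and \eqref{ito}, $\E\int(b\cdot\dot w+\nabla\cW\cdot w)=\E[b\cdot w](\tau_1)$. So the right-hand side of \eqref{gibbs} equals
\begin{equation}\label{cost}
 P\int\beta\dd\tau+\E\int\cB(w)\dd\tau+\E\big[U(X+w)-U(X)-\nabla U(X)\cdot w\big](\tau_1).
\end{equation}
Jensen's inequality now yields (i).

In (ii), the hypothesis and monotonicity in $\beta$ give $\ln z\in L^1(\mu)$. Moving $\tau_0$ back by $t$ replaces $z$ by $z_t=e^{-t\cL}z$, which tends to $\cZ(\beta)$ in $L^2(\mu)$. Since $0\le-\ln z_t\le e^{-t\cL}(-\ln z)$, the logarithms are uniformly integrable. Thus we may assume $\E[-\ln z]\le-\ln\cZ(\beta)+1$.

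Draw the initial values of the diffusions from their joint stationary law. Given these, draw $Y$ from the normalised path measure in the definition of $z(X_{\tau_0})$. The second fact provides $B$, and we solve the equations of Lemma \ref{basic} with this $B$. Then $w:=Y-X$ is admissible and \eqref{gibbs} is an equality. The last term of \eqref{cost} is non-negative because $U$ is convex. Finally, truncate every $w_i$ to $[0,u]$. Each difference $w_j-w_i$ moves towards zero without changing sign, so $w$ stays admissible and $\cB(w)$ does not increase.
\end{proof}

Next we compare the stationary diffusions $X$ and $X'$ in two boxes of lengths $L<L'$. Put
\begin{equation}\label{two}
\begin{gathered}
 \xi_i:=X_i'-X_i,\qquad d_k:=\xi_{k+1}-\xi_k,\qquad \delta_{ij}:=\xi_j-\xi_i,\qquad \Pi:=P(L)-P(L'),\\
 J_{ij}:=W_{ij}'(r_{ij}')-W_{ij}'(r_{ij})=c_{ij}\delta_{ij},\qquad J_k:=\sum_{i\le k<j}J_{ij},
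\end{gathered}
\end{equation}
where $c_{ij}\ge0$ is the mean of $W_{ij}''$ between $r_{ij}$ and $r_{ij}'$. Then $\xi_0=0$, $\xi_{N+1}=L'-L$ and $\E J_k=\Pi$. The noise cancels in $\xi$, so $\xi$ is regular and $\dot\xi$ is the difference of the two drifts. From \eqref{force} and \eqref{ito},
\begin{equation}\label{EL}
 \E\big[\dot\xi_i\dot F+(J_{i-1}-J_i)F\big]=0,\qquad 1\le i\le N,
\end{equation}
for stationary regular $F$. The time-integrated identity holds for regular $F$ with compact support in time. If $F_0,\dots,F_{N+1}$ are stationary and regular, and $F_0$, $F_{N+1}$ are constants, summation gives
\begin{equation}\label{green}
 \E\Big[\sum_{i=1}^N\dot\xi_i\dot F_i+\sum_{i<j}J_{ij}(F_j-F_i)\Big]=\Pi\,(F_{N+1}-F_0).
\end{equation}

\begin{lemma}[Gap monotonicity]\label{gap}
Almost surely $d_k\ge0$ for all $k$.
\end{lemma}

\begin{proof}
Let $f$ be smooth, bounded and non-decreasing, and put $f_k:=f(d_k)$. Use \eqref{EL} with $F=f_{i-1}-f_i$ and sum over $i$. The kinetic terms add up to $\sum_kf'(d_k)\dot d_k^2\ge0$, so
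\begin{equation}\label{kato}
 \E\sum_{i=1}^N(J_{i-1}-J_i)(f_{i-1}-f_i)\le0 .
\end{equation}
Fix $l$ and insert $\delta_{ij}=\sum_{i\le l<j}d_l$. The coefficient of $d_l$ in $J_{i-1}-J_i$ is $-a_i$ for $i\le l$ and $a_i'$ for $i>l$, where
\[
 a_i:=\sum_{j>l}c_{ij},\qquad a_i':=\sum_{h\le l}c_{hi}.
\]
Both configurations are ordered and $W''$ is non-increasing. Hence $0\le a_1\le\dots\le a_l$ and $a'_{l+1}\ge\dots\ge a_N'\ge0$. The barrier contributes only to $a_l$ and $a'_{l+1}$, and it makes the inequality next to each of them strict. Summing by parts, we rewrite \eqref{kato} as
\[
 \E\sum_{k\ne l}m_{kl}\,(f_l-f_k)\,d_l\le0,\qquad m_{kl}\ge0,\quad m_{l\pm1,l}>0 .
\]
Now let $f\downarrow1_{[0,\infty)}$. Then every summand is non-negative, and it is positive if $d_l<0\le d_k$ and $|k-l|=1$. So almost surely either all $d_k$ are negative or none is. Since $\sum_kd_k=L'-L>0$, none is.
\end{proof}

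\begin{lemma}\label{convex}
The functions $E$ and $P$ are convex, and $P=-E'$. For any two lengths $L,L'$,
\begin{equation}\label{breg}
 E(L')-E(L)+P(L)(L'-L)=\E\,\cB(X'-X).
\end{equation}
\end{lemma}

\begin{proof}
Expand $E(L')=\E[\frac12|b+\dot\xi|^2+\cW(X')]$ around $X$. By \eqref{force} and \eqref{ito}, the terms linear in $\xi$ add up to $-P(L)(L'-L)$. This proves \eqref{breg}. So $E$ is strictly convex with subgradient $-P$.

Let $L_1<L_2<L_3$ have pressures $P_1>P_2>P_3$, and use superscripts for the quantities \eqref{two} of a pair of boxes. Lemma \ref{gap} implies $c^{23}_{ij}\le c^{12}_{ij}$. Apply the Cauchy--Schwarz inequality to \eqref{green} for the pair $23$ with $F=\xi^{12}$. Bounding $c^{23}$ by $c^{12}$ in the factor containing $\xi^{12}$, and using \eqref{green} again, we get
\[
 (P_2-P_3)^2(L_2-L_1)^2\le(P_2-P_3)(L_3-L_2)\,(P_1-P_2)(L_2-L_1).
\]
Thus $P$ is convex. In particular it is continuous, and $P=-E'$.
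\end{proof}

The last lemma compares the cost of a small displacement with that of a fixed compression or dilation.

\begin{lemma}\label{point}
Let $V\in C^2((0,\infty))$ be convex with $V''$ non-increasing. Put $D(r;v):=V(r+v)-V(r)-V'(r)v$, and let $|t|\le1$.
\begin{enumerate}
\item[(i)] $D(r;v)$ is non-increasing in $r$.
\item[(ii)] If $0\le\delta<r$ and $J=V'(r)-V'(r-\delta)$, then $D(r;t\delta)\le\frac12t^2\delta J$.
\item[(iii)] If $\delta\ge0$ and $J=V'(r+\delta)-V'(r)$, then $D(r;v)\ge tJv-\frac12t^2\delta J$ for all $v>-r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula $D(r;v)=v^2\int_0^1(1-y)V''(r+yv)\dd y$ gives (i). For (ii), use $V''(r+yt\delta)\le V''(r-y\delta)$. The right-hand side increases with $y$, so the weight $1-y$ may be replaced by its mean $\frac12$. For (iii) with $\delta>0$, concavity of $V'$ gives $D(r;v)\ge(J/\delta)\int_0^v\min\{y,\delta\}\dd y$. This convex function of $v$ lies above its tangent at $v=t\delta$, which is the claimed bound.
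\end{proof}

\section{Proof of Theorems \ref{main} and \ref{xray}}\label{proof}

We need the following a priori estimates.

\begin{lemma}\label{apriori}
Let $L\ge1$, and let $L/N$ lie in a fixed compact subset of $(0,\infty)$. There is a constant $C$, depending only on this set and on $W$, such that for all $\nu\le\nu_0(N,L)$ we have $P\le C$ and
\begin{enumerate}
\item[(i)] $\E\big|r_{ij}-(j-i)\frac L{N+1}\big|^6\le C(j-i)^3$ for $0\le i<j\le N+1$,
\item[(ii)] $\sum_{i\le k}\|b_i\|^2\le Ck$ for $1\le k\le N$,
\item[(iii)] $\E|W'(r_{ij})|\le C(j-i)^{-3}$ for $1\le i<j\le N$,
\item[(iv)] $\sigma_k+P=\cL\varphi_k+f_k$ with $\|\varphi_k\|\le C\sqrt{k+1}$ and $\|f_k\|\le C/\sqrt{k+1}$, for $0\le k\le N$.
\end{enumerate}
\end{lemma}

Put $a:=1/\rho$ and fix $\varepsilon\in(0,a/2)$. We take $L$ large and then $\nu$ small. Constants do not depend on $L$, $T$ or $\nu$. We compare the box of length $L$ with those of lengths $L\pm\varepsilon(N+1)$ and define
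\[
 Z_\pm^2:=\varepsilon^{-1}\big|P(L)-P\big(L\pm\varepsilon(N+1)\big)\big|.
\]
As $\nu\downarrow0$, we have $P\to P_N$ (see the appendix). By Lemma \ref{thermo}, therefore,
\begin{equation}\label{Zlim}
 \lim_{L\to\infty}\lim_{\nu\downarrow0}Z_\pm^2=\varepsilon^{-1}|p(a)-p(a\pm\varepsilon)|>0 .
\end{equation}
Lemma \ref{convex} and the bound $P(L/2)\le C$ give
\begin{equation}\label{Delta}
 0\le\Delta_u:=E(L-u)-E(L)-Pu\le u\big(P(L-u)-P(L)\big)\le C/N .
\end{equation}
We fix a smooth $\kappa:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\begin{proposition}\label{lower}
For all $T\ge C$,
\[
 -\ln\cG(T)\le\frac{Z_-u^2}\pi\ln\min\{T,N\}+C .
\]
\end{proposition}

\begin{proof}
Write $Z=Z_-$, and use the notation \eqref{two} for the pair of lengths $L-\varepsilon(N+1)<L$. The cost $\cB$ still refers to the diffusion $X$ in the box of length $L$. By Lemma \ref{gap}, the random labels $s_i:=\xi_i/\varepsilon$ satisfy $0=s_0\le s_1\le\dots\le s_{N+1}=N+1$.

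\emph{The profile.} Let $R$ be a large constant, $T':=T+4R/Z$ and $\ell:=\min\{ZT'/4,N\}$. For $s\ge0$ and $t\in\R$ set
\[
 \vartheta(s,t):=\frac12+\Big(1-\kappa\Big(\frac{\sqrt{s^2+t^2}}R\Big)\Big)
 \Big[\kappa\Big(\frac{|t|}\ell\Big)\frac{\arctan(t/s)}\pi+\Big(1-\kappa\Big(\frac{|t|}\ell\Big)\Big)\frac{\operatorname{sgn}t}2\Big]
\]
and
\[
 h(s,\tau):=u\,\kappa\Big(\frac s{2\ell}\Big)\,\vartheta\big(s,Z\min\{\tau,T'-\tau\}\big).
\]
The function $h$ is smooth, takes values in $[0,u]$ and vanishes for $\tau\notin[-2\ell/Z,T'+2\ell/Z]$. The wall path $\beta:=h(0,\cdot)$ equals $u$ on an interval of length $T$, and $\int\beta\le uT+C$.

On $0\le s\le N+1$, the derivatives of $h$ of order $n=1,2$ are bounded by $C\varrho^{-n}$, where $\varrho:=R+s+\min\{|\tau|,|\tau-T'|\}$ and $C$ does not depend on $R$. They vanish unless $\varrho\le C\ell$. We choose $R$ so that $|\partial_sh|\le\varepsilon$. Around each of the times $0$ and $T'$, on a half-annulus with radii $2R$ and $\ell$ in the variables $(s,Z\tau)$, the function $h$ is $u/\pi$ times an angle. Hence
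\begin{equation}\label{dir}
 \frac12\int\!\!\int_0^{N+1}\big[(\partial_\tau h)^2+Z^2(\partial_sh)^2\big]\dd s\dd\tau\le\frac{Zu^2}\pi\ln\ell+C .
\end{equation}

\emph{The cost of $\hat w_i:=h(s_i,\tau)$.} We have $\hat w_j-\hat w_i=t_{ij}\delta_{ij}$, where $\varepsilon t_{ij}$ is the mean of $\partial_sh$ over $[s_i,s_j]$. Since $|t_{ij}|\le1$ and $d_k<g_k$, the configuration $X+\hat w$ is strictly increasing. Fix $\tau$ and put $Q(s):=\int_0^s(\partial_sh)^2$. Lemma \ref{point}(ii) and Jensen's inequality give
\[
 D_{ij}(\hat w_j-\hat w_i)\le\frac1{2\varepsilon}J_{ij}\big(Q(s_j)-Q(s_i)\big).
\]
The time derivative of $\hat w_i$ is $\partial_\tau h+\partial_sh\,\dot s_i$. The mixed term in its square has the form $f(s_i)\dot s_i$, so it has mean zero by stationarity. Applying \eqref{green} with $F_i=Q(s_i)$, and using $\Pi=\varepsilon Z^2$, we find
\[
 \E\,\cB(\hat w)\le\frac12\sum_{i=1}^N\E\,(\partial_\tau h)^2(s_i,\tau)+\frac{Z^2}2Q(N+1).
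\]
The function $\bar f(s):=\int(\partial_\tau h)^2\dd\tau$ satisfies $\bar f\le C$ and $|\bar f'(s)|\le C(1+s)^{-2}$. By Lemma \ref{apriori}(i), $\E|s_i-i|^6\le Ci^3$. Treating the event $s_i<i/2$ separately, we get $\E|\bar f(s_i)-\bar f(i)|\le Ci^{-3/2}$. Thus $\sum_i\E\bar f(s_i)\le\int_0^{N+1}\bar f+C$, and \eqref{dir} yields
\begin{equation}\label{hatcost}
 \E\int\cB(\hat w)\dd\tau\le\frac{Zu^2}\pi\ln\ell+C .
\end{equation}

\emph{The trial displacement.} Let $X''$ be the diffusion in the box of length $L-u$, and put $y_i:=X_i''+u-X_i$. Then $y_0=u$ and $y_{N+1}=0$. Lemma \ref{gap} gives $0\le y_i\le u$, and \eqref{breg} gives $\E\,\cB(y)=\Delta_u$.

The displacement $w_i:=\min\{y_i,\hat w_i\}$ is admissible for $\beta$ and vanishes outside the time support of $h$. The difference $w_j-w_i$ lies between $y_j-y_i$ and $\hat w_j-\hat w_i$, so $\cB(w)\le\cB(y)+\cB(\hat w)$. Theorem \ref{var}(i), monotonicity of $\cZ$ and \eqref{hatcost} imply
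\[
 -\ln\cZ(u1_{[0,T]})\le-\ln\cZ(\beta)\le PuT+\Delta_u\Big(T'+\frac{4\ell}Z\Big)+\frac{Zu^2}\pi\ln\ell+C .
\]
The claim follows from \eqref{FK} and \eqref{Delta}.
\end{proof}

\begin{proposition}\label{upper}
There is a constant $C_1$ with the following property. For every integer $m\ge2$ there is a $C$ such that, for $C\le T\le N$,
\[
 -\ln\cG(T)\ge\Big(1+\frac2m\Big)^{-1}\Big(\frac{Z_+u^2}\pi-\frac{C_1}m\Big)\ln T-C .
\]
\end{proposition}

\begin{proof}
Write $Z=Z_+$, and use the notation \eqref{two} for the pair $L<L+\varepsilon(N+1)$. Then $\Pi=\varepsilon Z^2$, and $d_k,J_{ij}\ge0$. The symbol $C_1$ denotes constants which do not depend on $m$ or on the constant $R=R(m)$ chosen below.

Take $w$ from Theorem \ref{var}(ii) for $\beta=u1_{[0,T]}$, on a time interval containing $[-T,2T]$. The hypothesis of that theorem was verified in the previous proof. Put $v_k:=w_{k+1}-w_k$ and $I:=\E\int\cB(w)\dd\tau$. By \eqref{FK} and \eqref{Delta},
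\begin{equation}\label{GI}
 -\ln\cG(T)\ge I-C .
\end{equation}
We bound $I$ from below in four steps.

\emph{Step 1: estimates on the dilated gas.} Let $\tilde\xi_i:=\xi_i-\varepsilon i$ and $\tilde J_k:=J_k-\Pi$. Lemma \ref{apriori}(i) and (ii) give $\|\tilde\xi_i\|\le C\sqrt i$ and $\sum_{i\le k}\|\dot\xi_i\|^2\le Ck$. Part (iv) and \eqref{ito} give
\begin{equation}\label{stress}
 \big|\E[F\tilde J_{i-1}]\big|\le C\big(i^{1/2}\|\dot F\|+i^{-1/2}\|F\|\big)
\end{equation}
for stationary regular $F$. The time-integrated bound holds for regular $F$ with compact support in time.

Let $\psi_0,\dots,\psi_N$ be numbers with $|\psi_i-\psi_{i-1}|\le Ci^{-2}$. Insert $d_k=\varepsilon+\tilde\xi_{k+1}-\tilde\xi_k$, sum by parts and use \eqref{EL} with $F=\tilde\xi_i$. This gives
\[
 \E\Big[\sum_{i\ge1}\psi_i\dot\xi_i^2+\sum_{k\ge0}\psi_kJ_kd_k\Big]
 =\varepsilon\Pi\sum_k\psi_k+\sum_{i\ge1}(\psi_{i-1}-\psi_i)\,\E[\tilde\xi_iJ_{i-1}] .
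\]
By \eqref{stress}, the last sum is at most $C\sum_ii^{-3/2}(1+\|\dot\xi_i\|)$ in modulus. This is bounded, by the Cauchy--Schwarz inequality on dyadic blocks. So
\begin{equation}\label{local}
 \E\Big[\sum_{i\ge1}\psi_i\dot\xi_i^2+\sum_{k\ge0}\psi_kJ_kd_k\Big]=\varepsilon\Pi\sum_k\psi_k+\Oh(1).
\end{equation}

\emph{Step 2: the dual field.} With $r:=(R^2+s^2+Z^2\tau^2)^{1/2}$ and $c_0:=\min\{1,Z\}/8$, define
\[
 \chi^0(s,\tau):=\frac{Zu}\pi\,\kappa\Big(\frac r{c_0T}\Big)\ln\frac Tr,\qquad \chi(s,\tau):=\chi^0(s,\tau)-\chi^0(s,\tau-T).
\]
The two terms of $\chi$ have disjoint supports. The derivatives of $\chi$ of order $n=1,2,3$ at $(k,\tau)$ are bounded by $C_1\varrho_k^{-n}$, where $\varrho_k:=R+k+\min\{|\tau|,|\tau-T|\}$. They vanish unless $\varrho_k\le C_1T$. Set
\[
 \theta_k:=\frac{\partial_\tau\chi(k,\tau)}\Pi,\qquad \eta_i:=\chi(i-1,\tau)-\chi(i,\tau),\qquad
 \theta_{ij}:=\frac1{\delta_{ij}}\sum_{k=i}^{j-1}\theta_kd_k ,
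\]
with $\theta_{ij}:=\theta_i$ if $\delta_{ij}=0$. We take $R$ so large that $|\theta_k|\le1$.

Since $\theta_{ij}$ is a convex combination of the $\theta_k$, we have $\sum\theta_{ij}^2\delta_{ij}J_{ij}\le\sum_k\theta_k^2J_kd_k$. Apply Lemma \ref{point}(iii) with $t=\theta_{ij}$, and the inequality $\frac12\dot w_i^2\ge A\dot w_i-\frac12A^2$ with $A=\eta_i+\theta_i\dot\xi_i$. As $\E\dot\xi_i=0$, we obtain
\begin{equation}\label{split}
 I\ge I_1-I_2+I_3-I_4,
\end{equation}
where
\begin{align*}
 I_1&:=\E\int\Big[\sum_i\eta_i\dot w_i+\Pi\sum_k\theta_kv_k\Big]\dd\tau,\\
 I_2&:=\frac12\,\E\int\Big[\sum_i\big(\eta_i^2+\theta_i^2\dot\xi_i^2\big)+\sum_k\theta_k^2J_kd_k\Big]\dd\tau,\\
 I_3&:=\E\int\Big[\sum_i\theta_i\dot\xi_i\dot w_i+\sum_k\theta_k\tilde J_kv_k\Big]\dd\tau,\\
 I_4&:=\E\int\sum_{i<j}J_{ij}\sum_{k=i}^{j-1}(\theta_k-\theta_{ij})v_k\dd\tau .
\end{align*}
By construction $\dot\eta_i=\Pi(\theta_{i-1}-\theta_i)$. After integration and summation by parts, only the wall term of $I_1$ remains:
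\begin{equation}\label{I1}
 I_1=-\int\partial_\tau\chi(0,\tau)\beta(\tau)\dd\tau=\frac{2Zu^2}\pi\ln T+\Oh(1).
\end{equation}
Next use \eqref{local} with $\psi_k=\int\theta_k^2\dd\tau$, and replace sums by integrals. This gives
\begin{equation}\label{I2}
 I_2=\frac12\int\!\!\int_0^\infty\big[(\partial_s\chi)^2+Z^{-2}(\partial_\tau\chi)^2\big]\dd s\dd\tau+\Oh(1)=\frac{Zu^2}\pi\ln T+\Oh(1).
\end{equation}

\emph{Step 3: the term $I_3$.} Sum by parts in $k$. The wall term $\theta_0\beta\tilde J_0$ has mean zero. By \eqref{EL} with $F=\theta_iw_i$,
\[
 I_3=\E\int\sum_{i\ge1}w_i\big[(\theta_{i-1}-\theta_i)\tilde J_{i-1}-\dot\theta_i\dot\xi_i\big]\dd\tau .
\]
We apply \eqref{stress} to the first term. In the second, $\dot\xi_i$ is the time derivative of $\tilde\xi_i$, and we integrate by parts in time. Since $0\le w_i\le u$,
\begin{equation}\label{I3}
 |I_3|\le C\int\sum_{i\ge1}\Big[i^{1/2}\varrho_i^{-2}\|\dot w_i\|+i^{1/2}\varrho_i^{-3}+i^{-1/2}\varrho_i^{-2}\Big]\dd\tau\le C(1+\sqrt I).
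\end{equation}

\emph{Step 4: the term $I_4$.} Pairs of neighbours do not contribute to $I_4$. For all other pairs, $W_{ij}$ is either $W$ or $0$.

Suppose first that $j-i>m$. Summation by parts bounds the inner sum by $3u\sum_{i<k<j}|\theta_k-\theta_{k-1}|$. Also $J_{ij}\le|W'(r_{ij})|$. By Lemma \ref{apriori}(iii), these pairs contribute at most
\[
 C_1\sum_{n>m}n^{-2}\int\sum_k|\theta_k-\theta_{k-1}|\dd\tau\le\frac{C_1}m\ln T .
\]

Now let $2\le j-i\le m$ and $i\le k<j$. For large $R=R(m)$ we have $|\theta_k-\theta_{ij}|\le m^{-3}t_k$ with $t_k:=C_1m^4\varrho_k^{-2}\le1$. Since $g_k\le r_{ij}$, Lemma \ref{point}(i) and (iii) give
\[
 t_kJ_{ij}|v_k|\le D_{k,k+1}(v_k)+\tfrac12t_k^2\delta_{ij}J_{ij}.
\]
Each $k$ belongs to at most $m^2$ such pairs. So these pairs contribute at most
\[
 \frac Im+C\,\E\int\sum_k\varrho_k^{-4}J_kd_k\dd\tau\le\frac Im+C,
\]
where we used \eqref{local} with $\psi_k=(1+k)^{-3}$.

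Insert these two bounds and \eqref{I1}--\eqref{I3} into \eqref{split}, and use $C\sqrt I\le I/m+C'$. We arrive at
\[
 \Big(1+\frac2m\Big)I\ge\Big(\frac{Zu^2}\pi-\frac{C_1}m\Big)\ln T-C .
\]
Together with \eqref{GI}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{xray}]
Let $\nu\downarrow0$ at fixed $N$, $L$ and $T$. The ground states, the energies and the semigroups converge (see the appendix), so both propositions hold for $\nu=0$. Proposition \ref{lower} extends to $T=\infty$ by taking the limit. Proposition \ref{upper} extends to $T>N$, with $\ln N$ in place of $\ln T$, because $\cG$ is non-increasing.

Divide by $\ln M_L$ and let $L\to\infty$, then $m\to\infty$, and finally $\varepsilon\downarrow0$. By \eqref{Zlim}, $Z_\pm u^2/\pi$ tends to $u^2\sqrt{-p'(a\pm)}/\pi=\zeta_\pm$. This proves \eqref{GT}, and hence Theorem \ref{main}.

The left-hand side of \eqref{spec} is at most $e\,\cG(1/\omega_L)$. It is at least $\cG(T)-e^{-\omega_LT}$ for every $T$. Taking $T=(\zeta+1)\,\omega_L^{-1}\ln\min\{\omega_L^{-1},L\}$ and using \eqref{GT}, we obtain \eqref{spec}.
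\end{proof}

\begin{proof}[Proof of Corollary \ref{soft}]
For positive functions write $f\prec f'$ if $f(x)f'(y)\le f(x\wedge y)f'(x\vee y)$ for all $x,y$, with coordinatewise minimum and maximum. Lemma \ref{order} below shows that $\Psi_0$, $\Psi_{u_1}$, $\Psi_V$, $\Psi_{u_2}$ are pairwise ordered in this sense. If $f_1\prec f_2\prec f_3$, then
\[
 (f_1f_3)(x)\,f_2^2(y)\le(f_1f_2)(x\wedge y)\,(f_2f_3)(x\vee y).
\]
For normalised functions, the four functions theorem recalled below then gives
\[
 \langle f_1,f_3\rangle\le\langle f_1,f_2\rangle\langle f_2,f_3\rangle\le\langle f_1,f_2\rangle .
\]
Hence $\langle\Psi_0,\Psi_{u_2}\rangle\le\langle\Psi_0,\Psi_V\rangle\le\langle\Psi_0,\Psi_{u_1}\rangle$, and Theorem \ref{main} applies.
\end{proof}

\appendix
\section{Proof of the auxiliary lemmata}

We use three classical results.
\begin{itemize}
\item Marginals of log-concave functions are log-concave (Pr\'ekopa; see \cite{BL}).
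\item If $f_1,\dots,f_4\ge0$ and $f_1(x)f_2(y)\le f_3(x\wedge y)f_4(x\vee y)$ on $\R^N$, then $\int f_1\int f_2\le\int f_3\int f_4$ (four functions theorem \cite[Thm.~2.1]{KR}).
\item A real random variable $Y$ with log-concave law satisfies $\E|Y|^6\le C(\E|Y|)^6$ with a universal $C$ \cite{Bor}.
\end{itemize}

\begin{lemma}\label{order}
For $\nu\ge0$, the ground state $\Psi$ is log-concave and satisfies $\Psi\prec\Psi$. The ground states in Corollary \ref{soft} satisfy $f\prec f'$ whenever $f$ precedes $f'$ in the list $\Psi_0,\Psi_{u_1},\Psi_V,\Psi_{u_2}$.
\end{lemma}

\begin{proof}
The argument for log-concavity is that of \cite{BL}. Extend the potentials by $+\infty$. By the Trotter--Kato formula \cite{Kat}, each ground state is a limit of normalised functions obtained from $1_{[0,L]^N}$ by alternately multiplying with $e^{-t\cW}$ and convolving with a Gaussian. Since $\cW$ is convex, both operations preserve log-concavity.

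A convex function of $x_j-x_i$ is submodular. If two one-body potentials have a non-increasing difference $V'-V$, then the total potentials satisfy $e^{-t\cW}\prec e^{-t\cW'}$. So multiplication preserves the relation $\prec$. Gaussian convolution preserves it by the four functions theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}]
Elliptic regularity gives $U\in C^3$. Lemma \ref{order} gives convexity and the sign of the mixed derivatives.

Let $d:=\min\{1,g_0,\dots,g_N\}$. We have $|\nabla^j\cW|\le Cd^{-\alpha-2-j}$ for $j\le2$. Harnack's inequality and interior estimates on balls of radius comparable to $d^{1+\alpha/2}$ bound $\nabla U$ and $\nabla^2U$, and hence $U$, by powers of $1/d$. For Lipschitz $f$, the eigenvalue equation implies $\E[\cW f^2]\le\E[Ef^2+\frac12|\nabla f|^2]$. Take $f=\max\{d,\eta\}^{-n}$. Then $|\nabla f|^2\le Cn^2d^{-2}f^2$, while $\cW\ge\nu(d^{-4}-1)$. Absorbing the gradient term and letting $\eta\downarrow0$ gives $\E d^{-2n}<\infty$ for every $n$.

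Since $-\cL U\le E$ and $U\to\infty$ at the boundary, the diffusion does not explode. It is the $\mu$-reversible process generated by $-\cL$. By convexity of $U$, the distance between two solutions with the same noise does not increase. So the joint process for several lengths is Feller. Time averages of its law, started from the product of the measures $\mu$, are tight, and every limit point is invariant.
\end{proof}

\emph{The limit $\nu\downarrow0$.} The quadratic forms decrease as $\nu\downarrow0$, and their domains contain the core $C_c^\infty$ of the form with $\nu=0$. Hence the semigroups converge strongly \cite{Sim}, $E(L)\to E_N(L)$, and the ground states converge in $H^1$. By Lemma \ref{convex}, the functions $P$ are convex and locally bounded, uniformly in small $\nu$. It follows that $E_N$ is convex and $C^1$, that $P\to P_N$ locally uniformly, and that $P_N$ is convex.

\begin{lemma}\label{virial}
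Let $\Lambda$ be an interval of length one, and let $n_\Lambda$ be the number of particles in it. With a universal constant $C$,
\[
 \E\Big[n_\Lambda^2+\sum_ib_i^2\,1_\Lambda(x_i)+\sum_{i<j}|W_{ij}'(r_{ij})|\,\big|\Lambda\cap(x_i,x_j)\big|\Big]\le C(1+P).
\]
\end{lemma}

\begin{proof}
For $\phi\in C^3([0,L])$ write $\phi_i:=\phi(x_i)$. Define
\[
 \mathsf A:=\sum_{i=1}^N\big(\phi_i\partial_i+\tfrac12\phi_i'\big),\qquad
 \mathsf Q:=\sum_{i=1}^N\big(\partial_i\phi_i'\partial_i+\tfrac14\phi_i'''\big)+\sum_{i<j}W_{ij}'(r_{ij})(\phi_j-\phi_i).
\]
A computation gives $[H,\mathsf A]=-\mathsf Q-\phi(0)\sigma_0+\phi(L)\sigma_N$. With $\gamma:=\mathsf A\Psi/\Psi$, this reads
\begin{equation}\label{comm}
 \mathsf Q\Psi/\Psi=-\cL\gamma-\phi(0)\sigma_0+\phi(L)\sigma_N .
\end{equation}
In particular $\langle\Psi,\mathsf Q\Psi\rangle=P(\phi(0)-\phi(L))$. Choose $-\phi'=\omega:=1/\cosh(\cdot-x_*)$ with $x_*\in\Lambda$. Since $\omega''\le\omega$,
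\begin{equation}\label{vir}
 \E\Big[\sum_i\omega(x_i)b_i^2+\sum_{i<j}|W_{ij}'|\int_{x_i}^{x_j}\omega\Big]\le\pi P+\frac14\,\E\sum_i\omega(x_i).
\end{equation}
The Neumann kinetic energy of $n$ fermions in an interval of length at most one is bounded below by the sum of the first $n$ Neumann eigenvalues. Therefore
\[
 \E\sum_ib_i^2\,1_{\Lambda'}(x_i)\ge\pi^2\,\E\sum_{j<n_{\Lambda'}}j^2
\]
for every unit interval $\Lambda'$. Summing over a partition into unit intervals, we bound the last term of \eqref{vir} by $\frac12\E\sum\omega(x_i)b_i^2+C$. The claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thermo}]
Here $\nu=0$. Dropping $W$, or placing the particles in disjoint cells of length $a/2$, gives
\[
 \frac{\pi^2}{6a^2}\le\frac{E_N(Na)}N\le\frac{2\pi^2}{a^2}+\sum_{n\ge1}W\big((n-\tfrac12)a\big).
\]
The right-hand side tends to $0$ as $a\to\infty$. By convexity, $P_N(Na)$ stays in a compact subset of $(0,\infty)$ when $a$ does.

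For $P>0$ let $\Gamma_N(P):=\min_L[E_N(L)+PL]$. The minimising box has pressure $P$. Place two such boxes at distance one. Lemma \ref{virial} passes to $\nu=0$ for $n_\Lambda$, and bounds the interaction between the boxes by $C\sum_nnW(n)$. Hence $\Gamma_{N+M}\le\Gamma_N+\Gamma_M+C$, locally uniformly in $P$.

Conversely, in a system of $N+M+1$ particles, drop the kinetic energy of particle $N+1$, its interactions, and all interactions across it. Conditioning on its position gives $\Gamma_{N+M+1}\ge\Gamma_N+\Gamma_M$. The two inequalities imply that $\Gamma:=\lim\Gamma_N/N$ exists and that
\begin{equation}\label{add}
 |\Gamma_N(P)-N\Gamma(P)|\le C\quad\text{locally uniformly in }P>0 .
\end{equation}
Since $E_N(L)=\max_P[\Gamma_N(P)-PL]$, with the maximum attained at $P_N(L)$, the limit $e$ exists. The convex, locally bounded functions $P_N(N\,\cdot)$ then converge locally uniformly to $p=-e'$. So $p$ is convex and positive, and it tends to $0$ at infinity. This forces $p'(a\pm)<0$.
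\end{proof}

We note that $p(a)\to\infty$ as $a\downarrow0$, and that $\Gamma(P)=\min_a[e(a)+Pa]$. Hence $\Gamma'=p^{-1}$ is locally Lipschitz.

\begin{proof}[Proof of Lemma \ref{apriori}]
The bound on $P$ was shown above. Since the ground states converge in $H^1$, it suffices to prove (i) and (ii) for $\nu=0$. In that case $P=P_N(L)$ and $E_N(L)+PL=\Gamma_N(P)$.

(i) Let $n:=j-i-1$, and put $E_0=\Gamma_0=0$. Drop the kinetic energies of particles $i$ and $j$, and keep only the interactions within the three blocks which they separate. Conditioning on $x_i$ and $x_j$, and using \eqref{add} for the whole system and for the outer blocks, we get
\[
 \E\big[E_n(r_{ij})+Pr_{ij}\big]\le n\Gamma(P)+C .
\]
On the other hand, \eqref{add} gives, for small $t>0$ and all $r>0$,
\[
 E_n(r)+Pr\ge\Gamma_n(P\pm t)\mp tr\ge n\Gamma(P)\pm t\big(n\Gamma'(P)-r\big)-Cnt^2-C .
\]
Taking $t$ proportional to $(n+1)^{-1/2}$ yields $\E|r_{ij}-n\Gamma'(P)|\le C\sqrt{j-i}$. The case $i=0$, $j=N+1$ allows us to replace $n\Gamma'(P)$ by $(j-i)L/(N+1)$. The law of $r_{ij}$ is log-concave, so (i) follows.

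(ii) Keep only the kinetic energy of the first $k$ particles and the full energy of the others. This gives $\frac12\sum_{i\le k}\|b_i\|^2\le\Gamma_N(P)-\Gamma_{N-k}(P)\le Ck$.

(iii) Monotonicity and \eqref{W} imply $|W'(r)|\le Cr^{-3}$ and $W''(r)\le Cr^{-4}$ for $r\ge1$. Thus $|W'(r)|\le C(1+r)^{-3}+Cr^{-\alpha-1}$, where the last term is needed only if $W''$ is unbounded. By (i) and Markov's inequality, $\E(1+r_{ij})^{-3}\le C(j-i)^{-3}$. In the unbounded case,
\[
 \E g_k^{-\alpha-1}\le C\big(1+\E|W'(g_k)|\big)\le C(1+P),\qquad 1\le k<N .
\]
Jensen's inequality then gives $\E r_{ij}^{-\alpha-1}\le C(j-i)^{-\alpha-1}$, and $\alpha+1\ge3$.

(iv) Let $\phi(x):=(1-x)_+^4$. By \eqref{comm},
\begin{equation}\label{dec}
 \sigma_0+P=-\cL\gamma+f_*,\qquad f_*:=P-\mathsf Q\Psi/\Psi,\qquad \E f_*=0 .
\end{equation}
Write $\gamma=\sum\gamma_i$ with $\gamma_i=\phi_ib_i+\frac12\phi_i'$. For $i\ne j$, integration by parts gives $\E\gamma_i\gamma_j=\frac12\E[\phi_i\phi_j\partial_i\partial_jU]\le0$. Hence $\|\gamma\|^2\le\sum\|\gamma_i\|^2\le C$ by Lemma \ref{virial}. In the same way, (ii) gives $\|\sum_{i\le k}b_i\|^2\le Ck$.

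To estimate $f_*$, transport a wave function $f$ unitarily along the map $x\mapsto x+t\phi(x)$. For small $|t|$ this map takes $(0,L)$ onto $(t,L)$. The energy of the transported function in the box $(t,L)$ is
\begin{align*}
 q_t(f)=\int\Big[&\sum_i\frac1{2(1+t\phi_i')^2}\Big(\partial_if-\frac{t\phi_i''f}{2(1+t\phi_i')}\Big)^2\\
 &+\sum_{i<j}W_{ij}\big(r_{ij}+t(\phi_j-\phi_i)\big)f^2\Big]\dd x .
\end{align*}
By Lemma \ref{convex}, $q_t(f)\ge E(L-t)\int f^2\ge(E+Pt)\int f^2$. The term of first order in $t$ in $q_t(f)$ is $\langle f,\mathsf Qf\rangle$. The coefficient of $t^2$ in $q_t(\Psi)$ is at most
\[
 C\,\E\Big[\sum_i(1+b_i^2)1_{\{x_i<1\}}+\sum_{i<j}W_{ij}''(r_{ij})(\phi_j-\phi_i)^2\Big].
\]
This is bounded by a constant $C_2$. To see this, use Lemma \ref{virial} together with
\[
 |\phi_j-\phi_i|\le4\big|(0,1)\cap(x_i,x_j)\big|,\qquad \min\{r,1\}W_{ij}''(r)\le C|W_{ij}'(r)|+C(1+r)^{-4}.
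\]
The last term is needed only for $1\le i<j\le N$, and its sum over the pairs with $x_i<1$ is controlled by the bound on $\E n_\Lambda^2$.

Now take $f=(1+tF)\Psi$ with $F\in C_c^1(\Omega_0)$, and expand to second order in $t$. The moment bounds of Lemma \ref{basic} justify the expansion. The terms of order zero and one cancel, and we obtain
\[
 \tfrac12\E|\nabla F|^2-2\E[Ff_*]+C_2\ge0 .
\]
Such $F$ form a form core for $\cL$. Therefore $\|\cL^{-1/2}f_*\|^2\le C_2$, and the spectral theorem gives $\|(\cL+\lambda)^{-1}f_*\|\le C\lambda^{-1/2}$. With $\lambda:=1/(k+1)$, put
\[
 \varphi_k:=-\gamma+\sum_{i\le k}b_i+(\cL+\lambda)^{-1}f_*,\qquad f_k:=\lambda(\cL+\lambda)^{-1}f_* .
\]
By \eqref{force} and \eqref{dec}, $\sigma_k+P=\cL\varphi_k+f_k$, and both norms obey the stated bounds.
\end{proof}

\end{document}
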